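\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
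\newcommand{\one}{\mathbf 1}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\title{The Levi Problem Over The Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Levi problem, in Grauert's form, for Berkovich analytic spaces over $\Z$ of any dimension and with any singularities. Such a space has a strictly plurisubharmonic exhaustion if and only if it is holomorphically convex and holomorphically separable. It is then an increasing union of dagger affinoids, and it satisfies Cartan's Theorems A and B and the Oka--Weil theorem. The Stein property cannot be tested over $\R$ and the $\Q_p$ separately. For the spaces made of a pseudoconvex domain of $\C^n$ and the non-Archimedean unit polydiscs, we show that it follows from the non-negativity of an Arakelov height built from the pluricomplex Green function. For balanced domains this condition is also necessary.
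\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An analytic space over $\Z$ holds complex and $p$-adic geometry in a single object. A typical function on it is a power series with integer coefficients subject to convergence conditions, and such functions are hard to construct. In complex geometry one seldom constructs functions by hand. By the solution of the Levi problem due to Grauert \cite{Gr1} and Narasimhan \cite{Na}, a space with a strictly plurisubharmonic exhaustion is Stein, and Theorems A and B do the rest. The usual proofs are not available over $\Z$. There is no $\ol\partial$-operator, and modules of sections are not vector spaces.

Bambozzi and Ben-Bassat \cite{BB} proposed the quotients of the dagger algebras $\Z\langle r^{-1}T\rangle^\dagger$ as local models for geometry over $\Z$. Their programme included Stein spaces, Theorems A and B, a link with Arakelov theory, and a way to deduce results over $\Z$ from results over $\R$ and the $\Q_p$. Stein spaces over valued fields are studied from this viewpoint in \cite{BBK}; see also \cite{Ki} and \cite{MP}. For Berkovich's spaces over $\Z$ \cite{Ber}, Poineau \cite{Po1} proved Theorems A and B for discs, annuli and lemniscates in the line, and recovered results of Harbater \cite{Ha}. Lemanissier and Poineau \cite{LP} proved them for closed polydiscs and dagger affinoids of all dimensions, and adapted Theorem B, without Theorem A, to an open setting. In these results the space is described by global functions from the start.

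In this article we produce the global functions from a local positivity condition. The main results are Theorems \ref{thm:levi} and \ref{thm:cartan}. The first says that an analytic space over $\Z$ is Stein, that is, holomorphically convex and separable, exactly when it has a strictly plurisubharmonic exhaustion. The second gives Theorems A and B, Oka--Weil approximation, and the equality of holomorphic and plurisubharmonic hulls for all Stein spaces over $\Z$. Our plurisubharmonic functions are modelled on the locally approximable functions of Chambert-Loir and Ducros \cite{CLD}. A related global notion over Banach rings is due to Pille-Schneider \cite{PS}.

We use the bumping method of \cite{Gr1} and \cite{AG}. Its analytic core is a consequence of Schwartz's theorem on compact operators: if restriction to a relatively compact open set is surjective on cohomology, then the cohomology of that set is finitely generated. Over $\Z$ this is false (Remark \ref{rem:schwartz}). Our replacement, Theorem \ref{thm:count}, is arithmetic. Because a non-zero integer has absolute value at least $1$, restriction to a smaller polydisc satisfies a superlinear estimate $\|f\|_\rho\le\|f\|_{\rho'}^\kappa$ with $\kappa>1$. The open mapping theorem, applied after taking the product with a disc, gives an almost linear estimate in the other direction. Together they show that all small cocycles are coboundaries.

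Plurisubharmonicity over $\Z$ is stronger than plurisubharmonicity on the fibres, and Section \ref{sec:heights} relates the difference to heights. A domain $\Omega\subset\C^n$ containing $0$, together with the non-Archimedean open unit polydiscs, forms a space $V(\Omega)$. If $\Omega$ is pseudoconvex then all its fibres are Stein. We show that $V(\Omega)$ itself is then Stein if and only if the Taylor coefficients of real holomorphic functions on $\Omega$ can be prescribed freely modulo $\Z$ (Theorem \ref{thm:lattice}). This holds when a height on $\mathbb P^{n-1}(\ol\Q)$, defined by the Azukawa metric of $\Omega$, is non-negative (Theorem \ref{thm:height}). The result is an arithmetic analogue of Grauert's criterion on negative normal bundles \cite{Gr2}. For $n=1$ the height is, up to sign, the degree that governs the formal-analytic surfaces of Bost and Charles \cite{BC}.

We consider only continuous plurisubharmonic functions. We do not address the other classical form of the problem, which asks whether locally Stein open subsets of affine space are Stein.

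\begin{notation}
We fix the following conventions.
\begin{itemize}
\item $\Z$ carries its usual absolute value. $\A^n$ is the space of multiplicative semi-norms on $\Z[T]=\Z[T_1,\dots,T_n]$, and $\cM(\Z)=\A^0$. The completed residue field at $x$ is $\cH(x)$.
\item A \emph{space} is an analytic space over $\Z$ in the sense of \cite{LP} which is Hausdorff and a countable union of compact sets. Locally it is a closed subspace of an open subset of some $\A^n$, so it is locally compact and second countable. It need not be reduced or flat over $\Z$.
\item Polyradii are compared componentwise. $D(r)=\{|T_i|<r_i\}$ and $\ol D(r)=\{|T_i|\le r_i\}$ are subsets of $\A^n$, and $n=0$ is allowed.
\item For $f=\sum a_\alpha T^\alpha\in\Z[[T]]$ we put $\|f\|_\rho=\sum|a_\alpha|\rho^\alpha$. The series of finite norm form the Banach ring $\cS(\rho)$.
\item $\|f\|_K$ is the maximum of $|f|$ on a compact set $K$.
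\item An \emph{exhaustion} is a continuous real function $\ph$ such that all sets $\{\ph\le c\}$ are compact.
\end{itemize}
\end{notation}

\section{Background Material}

\subsection{Polish groups}

A Polish group is a separable, completely metrizable topological group. All of ours are abelian. The class is stable under countable products, closed subgroups and quotients by closed subgroups.

\begin{lem}\label{lem:open}
A continuous homomorphism of Polish groups with countable cokernel is open. In particular it is surjective if its image is dense, and it is a homeomorphism if it is bijective.
\end{lem}
\pf The image is a non-meagre analytic subgroup, so it is open by Pettis's theorem \cite[9.9, 21.6]{Ke}. A continuous surjective homomorphism of Polish groups is open \cite[1.2.6]{BK}. \epf

We also use the Mittag-Leffler theorem. If $E_1\leftarrow E_2\leftarrow\cdots$ is a tower of Polish groups and continuous maps with dense image, then $\varprojlim^1E_k=0$ and $\varprojlim E_k$ has dense image in each $E_k$. Finally, for a sheaf $\cF$ and an increasing union $U=\bigcup U_k$ of open sets there are exact sequences
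\begin{equation}\label{eq:milnor}
0\to{\varprojlim}^1H^{q-1}(U_k,\cF)\to H^q(U,\cF)\to\varprojlim H^q(U_k,\cF)\to0 .
\end{equation}

\subsection{Analytic spaces over $\Z$}

The following theorem lists what we need from the work of Poineau and of Lemanissier and Poineau.

\begin{thm}\label{thm:LP}
\begin{enumerate}
\item The structure sheaf of a space is coherent \cite{Po2}.
\item Morphisms $X\to\A^n$ correspond bijectively to elements of $\cO(X)^n$, and fibre products exist \cite[Ch.~4]{LP}.
\item If $f$ is finite, that is, closed with finite fibres, then $f_*$ preserves coherence \cite[Ch.~5]{LP}.
\item The ring of germs of functions along $\ol D(r)$ is $\Z\langle r^{-1}T\rangle^\dagger=\bigcup_{\rho>r}\cS(\rho)$ \cite[\S3.2.2]{Po1}.
\item A coherent sheaf on $\ol D(r)$ is generated by its global sections and has no higher cohomology \cite[Ch.~8]{LP}.
\item Let $U\subset\A^n$ be open, let $x\in U$, and let $I\subset\cO_x$ be an ideal. If a sequence of elements of $\cO(U)$ with germs in $I$ converges uniformly to $f\in\cO(U)$, then $f_x\in I$ \cite[Ch.~3 and 8]{LP}.
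\end{enumerate}
\end{thm}

\begin{rem}\label{rem:LP}
We record some consequences.

By (4), $\cO(D(r))=\bigcap_{\rho<r}\cS(\rho)$. The norms $\|\cdot\|_\rho$ make it a Polish group in which $\Z[T]$ is dense.

Statement (6) extends to submodules $M\subset\cO_x^m$. Apply it at $(x,0)\in\A^{n+m}$ to the ideal generated by $(Y)^2$ and the $\sum f_iY_i$ with $f\in M$. By Weierstrass division \cite{Po2}, the local ring there is $\cO_x[Y]/(Y)^2$ modulo $(Y)^2$.

Since spaces are Hausdorff, diagonals and graphs are closed immersions. Two points with the same image come from a point of the fibre product, as one sees by embedding their residue fields in a common complete field. The points of $X\times Y$ over given compact subsets of $X$ and $Y$ form a compact set.

A finite injective morphism $f$ which is surjective on local rings is a closed immersion. Indeed, the kernel of $\cO\to f_*\cO$ is coherent by (3), and the inverse of $f$ on the corresponding subspace is a morphism by (2).
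\end{rem}

\section{Modules of sections}

In this section we topologize the sections of a coherent sheaf $\cF$ on a space $X$, and we collect the formal properties of approximation.

\subsection{Charts}

\begin{defn}
A \emph{chart} of $X$ is an open set $W=j^{-1}(D(r))$, where $j:W^+\to D(r^+)$ is a closed immersion of an open set $W^+\subset X$ and $r<r^+$. The components of $j$ are the \emph{coordinates} of $W$. For $\rho<r$ we write $W(\rho)=j^{-1}(D(\rho))$.
\end{defn}

A chart lies in the compact dagger affinoid $j^{-1}(\ol D(r))$. Charts form a basis of the topology. Indeed, the sets $\{|T_i|<r_i,\ |f_k|<s_k,\ |g_l|>t_l\}$, with finitely many $f_k,g_l\in\Z[T]$ and $t_l>0$, form a basis of $\A^n$, and $(T,f,1/g)$ is a closed immersion of such a set into a polydisc.

Using graphs we get two more constructions. If $f:X'\to X$ is a morphism and $W'$ is a chart of $X'$, then $W'\cap f^{-1}(W)$ is a chart with coordinates $(j',j\circ f)$. In particular, finite intersections of charts are charts. If $g\in\cO(W)^m$, $\rho<r$ and $s$ is a polyradius, then the \emph{polyhedron}
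\begin{equation}\label{eq:poly}
\{x\in W(\rho)\ :\ |g_k(x)|<s_k\text{ for all }k\}
\end{equation}
is a chart with coordinates $(j,g)$.

By Theorem \ref{thm:LP}(5) there is an exact sequence $\cO^l\to\cO^m\to j_*\cF\to0$ near $\ol D(r)$. We call it a \emph{presentation} of $\cF$ on $W$.

\begin{lem}\label{lem:chart}
If $W$ is a chart then $H^q(W,\cF)=0$ for $q\ge1$. For any presentation the sequence $\cO(D(r))^l\to\cO(D(r))^m\to\cF(W)\to0$ is exact, and the first map has closed image.
\end{lem}
\pf Let $\cG$ be coherent near $\ol D(r)$ and let $\rho_k$ increase strictly to $r$. The towers $H^q(D(\rho_k),\cG)$ and $H^q(\ol D(\rho_k),\cG)$ are interleaved. For $q\ge1$ the second is zero. For $q=0$ it is a quotient of a finite power of the tower $\cO(\ol D(\rho_k))$, which is interleaved with $\cS(\rho_k)$. Its $\varprojlim^1$ therefore vanishes. By (\ref{eq:milnor}), $H^q(D(r),\cG)=0$ for $q\ge1$. Apply this to $j_*\cF$ and to the kernels in the presentation. The last assertion follows from Theorem \ref{thm:LP}(6) for modules. \epf

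\begin{prop}\label{prop:top}
The groups $\cF(U)$, for $U\subset X$ open, carry Polish topologies with the following properties.
\begin{enumerate}
\item On a chart it is the quotient topology of any presentation. In general it is induced by the restrictions to the members of any countable open covering.
\item Restrictions, pull-backs along morphisms and multiplication by functions are continuous. So is $\|\cdot\|_K$ on $\cO(U)$ for compact $K\subset U$.
\item For $x\in U$ and any submodule $M\subset\cF_x$, the subgroup $\{s:s_x\in M\}$ is closed.
\end{enumerate}
\end{prop}
\pf By Lemma \ref{lem:chart}, a choice of coordinates and generators on a chart gives a Polish topology. Let $f:X'\to X$ be a morphism. Make such choices for $\cF$ on $W$ and for $f^*\cF$ on a chart $W'\subset f^{-1}(W)$. Give $f^*\cF(W')$ a second topology, using the coordinates $(j',j\circ f)$ and both sets of generators. The pull-back from $\cF(W)$ and the identity from the first topology are continuous into the second, because they lift to inclusions of modules of power series. By Lemma \ref{lem:open} the two topologies agree. So pull-backs are continuous, and the case $f=\mathrm{id}$ shows that the choices do not matter.

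A countable covering of $U$ by charts $W_i$ identifies $\cF(U)$ with a closed subgroup of $\prod\cF(W_i)$. Adding countably many charts refines this Polish topology, so by Lemma \ref{lem:open} it does not change it. The remaining statements are checked on charts, using Theorem \ref{thm:LP}(6) for (3). \epf

\begin{lem}\label{lem:exp}
Let $D=D(r')$ have coordinates $S=(S_1,\dots,S_N)$, and let $\wt\cF$ be the pull-back of $\cF$ to $X\times\A^N$. Every $s\in\wt\cF(U\times D)$ is the sum of a convergent series $\sum s_\alpha S^\alpha$ with $s_\alpha\in\cF(U)$. The maps $s\mapsto s_\alpha$ are additive and compatible with shrinking $U$ and $D$. For $\cF=\cO$ they give a ring homomorphism to $\cO(U)[[S]]$, and $\sum\|s_\alpha\|_K\,\rho^\alpha<\infty$ for all compact $K\subset U$ and $\rho<r'$.
\end{lem}
\pf If $W$ is a chart of $X$, then $W\times D$ is a chart of $X\times\A^N$, on which $\wt\cF$ has a presentation whose matrix does not involve $S$. Define $s_\alpha$ by lifting $s$ to a tuple of power series and taking the coefficient of $S^\alpha$. This is well defined by Lemma \ref{lem:chart}. The $s_\alpha$ with $|\alpha|\le k$ are the only sections for which $s-\sum_{|\alpha|\le k}s_\alpha S^\alpha$ lies in $(S)^{k+1}\wt\cF(W\times D)$. So they do not depend on the choices, commute with restriction, and glue. The other statements hold for power series. \epf

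\subsection{Runge subsets}

The sheaf $\cF$ is fixed, and we omit it from the terminology.

\begin{defn}
An open set $U$ is \emph{acyclic} if $H^q(U,\cF)=0$ for all $q\ge1$. It is \emph{Runge} in an open set $V\supset U$ if it is acyclic and $\cF(V)\to\cF(U)$ has dense image.
\end{defn}

\begin{lem}\label{lem:union}
Let $U=\bigcup U_k$ be an increasing union. If each $U_k$ is Runge in $U_{k+1}$, then $U$ is acyclic and each $U_k$ is Runge in $U$. If each $U_k$ is Runge in $V$, then so is $U$.
\end{lem}
\pf Combine the Mittag-Leffler theorem, (\ref{eq:milnor}) and Proposition \ref{prop:top}(1). \epf

\begin{lem}\label{lem:bump}
Let $U\subset U'$ and $W$ be open sets with $U'\setminus U\subset W$. Suppose that $U\cap W$ and $U'\cap W$ are Runge in $W$. Then $H^q(U',\cF)\to H^q(U,\cF)$ is surjective for $q\ge1$. If $H^1(U',\cF)$ is countable, these maps are bijective and $\cF(U')\to\cF(U)$ has dense image.
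\end{lem}
\pf The Mayer--Vietoris sequence of $U'=U\cup(U'\cap W)$ gives surjectivity for $q\ge1$ and bijectivity for $q\ge2$. For $q=1$ it identifies the kernel with the cokernel of the difference map
\[ d:\cF(U)\oplus\cF(U'\cap W)\to\cF(U\cap W). \]
The image of $d$ is dense. If $H^1(U',\cF)$ is countable, Lemma \ref{lem:open} shows that $d$ is surjective and open. Given $s\in\cF(U)$, choose $t_k\in\cF(U'\cap W)$ with $d(s,t_k)\to0$. Then choose $(a_k,b_k)\to0$ with $d(a_k,b_k)=d(s,t_k)$. The sections $s-a_k$ and $t_k-b_k$ glue to a section on $U'$, and $s-a_k\to s$. \epf

\section{A countability theorem}

The aim of this section is to supply the countability required in Lemma \ref{lem:bump}.

\begin{rem}\label{rem:schwartz}
Let $I\Subset I'$ be open intervals in the Archimedean branch of $\cM(\Z)$, and let $E$ be an elliptic curve over $\R=\cO(I')$. Then $E\times I\Subset E\times I'$, and $H^1(E\times I',\cO)\to H^1(E\times I,\cO)$ is the identity of $\R$. So surjectivity of restriction does not even imply countability. We shall ask for it after taking the product with a disc.
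\end{rem}

\begin{lem}\label{lem:super}
If $\kappa\ge1$ and $\rho_i\le(\rho_i')^\kappa$ for all $i$, then $\|f\|_\rho\le\|f\|_{\rho'}^\kappa$ for all $f\in\Z[[T]]$. If $\rho<\rho'$, this applies to every $\kappa>1$ close enough to $1$.
\end{lem}
\pf Every integer $a$ satisfies $|a|\le|a|^\kappa$. Hence
\[\sum|a_\alpha|\rho^\alpha\le\sum\big(|a_\alpha|\rho'^{\alpha}\big)^\kappa\le\Big(\sum|a_\alpha|\rho'^{\alpha}\Big)^\kappa.\]
\epf

Let $\Delta=D(2)\subset\A^1$, with coordinate $S$.

\begin{thm}\label{thm:count}
Let $\cF$ be a coherent sheaf on a space $X$, let $U\Subset U'$ be open sets and let $q\ge1$. If $H^q(U'\times\Delta,\wt\cF)\to H^q(U\times\Delta,\wt\cF)$ is surjective, then $H^q(U,\cF)$ is countable.
\end{thm}
\pf Cover $\ol U$ by a finite family $\cW$ of charts $W_i\subset U'$, with polyradii $r_i$. Choose $0<\lambda<\mu<1$ such that the $W_i(\lambda r_i)$ still cover $\ol U$. Let $\cV$ be a countable family of charts with union $U$ which refines $(W_i(\lambda r_i))_i$. By Lemma \ref{lem:chart} and Leray's theorem, the \v Cech complexes of $\cW$ and $\cV$ compute the cohomology of their unions, also after taking the product with $\Delta$. Consider the Polish groups of cocycles and cochains
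\[ Z=Z^q(\cW,\cF),\qquad C=C^{q-1}(\cV,\cF),\qquad Y=Z^q(\cV,\cF), \]
and their analogues $\wt Z,\wt C,\wt Y$ for $\wt\cF$ and the products with $\Delta$. By hypothesis
\[ \pi:\wt Z\oplus\wt C\to\wt Y,\qquad (z,c)\mapsto z|_\cV+\partial c \]
is surjective, hence open. Taking constant terms in $S$ shows that $Z\to H^q(U,\cF)$ is surjective. As $Z$ is separable, it suffices to show that this map kills a neighbourhood of $0$.

Each $(q+1)$-fold intersection $W_I$ is a chart whose polyradius $r_I$ is the concatenation of the $r_i$, $i\in I$. Fix a presentation of $\cF$ on each of them. An element $z\in Z$ then lifts to a finite tuple of power series. For $\nu<1$, let $\|z\|_\nu$ be the infimum, over all lifts, of the sum of their norms at the polyradii $\nu r_I$. Define $\|\cdot\|_{\nu,\sigma}$ on $\wt Z$ in the same way, using the radius $\sigma<2$ for $S$. These semi-norms are continuous. By Lemma \ref{lem:super} there is $\kappa>1$ with
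\[ \|z\|_\lambda\le\|z\|_\mu^\kappa\qquad(z\in Z). \]
Fix $\sigma\in(1,2)$ with $\sigma^\kappa>2$, and put $B_k=\{z\in Z:\|z\|_\mu\le\sigma^{-k}\}$.

If $z\in B_k$, then $zS^{k+1}$ has a lift of total norm at most $2^{k+2}\sigma^{-\kappa k}$ at the polyradii $(\lambda r_I,2)$. This bound tends to $0$. Since $\cV$ refines the charts $W_i(\lambda r_i)$, the elements $(zS^{k+1})|_\cV$ tend to $0$ in $\wt Y$ as $k\to\infty$, uniformly for $z\in B_k$. As $\pi$ is open, we may choose for every $k$ and $z\in B_k$ a decomposition
\[ (zS^{k+1})|_\cV=\tilde z|_\cV+\partial\tilde c \]
in such a way that $(\tilde z,\tilde c)\to0$ as $k\to\infty$, again uniformly in $z$. In particular there is $k_0$ such that $\|\tilde z\|_{\mu,\sigma}\le1$ whenever $k\ge k_0$. The coefficient of $S^{k+1}$ in $\tilde z$ is then a cocycle in $B_{k+1}$.

Start from any $z_{k_0}\in B_{k_0}$ and iterate. We get $z_k\in B_k$ and a sequence $\tilde c_k\to0$ in $\wt C$ with
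\[ z_k|_\cV=z_{k+1}|_\cV+\partial c_k, \]
where $c_k$ is the coefficient of $S^{k+1}$ in $\tilde c_k$. Consider one of the charts occurring in $C$, with a presentation, and a polyradius $\rho$ smaller than its own. For large $k$ the corresponding component of $\tilde c_k$ has a lift of norm at most $1$ at $(\rho,\sigma)$. That of $c_k$ then has a lift of norm at most $\sigma^{-k-1}$ at $\rho$. So $\sum c_k$ converges in $C$. Since $z_k|_\cV\to0$, we conclude that $z_{k_0}|_\cV=\partial\sum c_k$. \epf

\section{Plurisubharmonic functions}

\subsection{Definitions and first properties}

For a space $U$, let $\cT(U)$ be the set of functions
\[ \max(a_0,\ c_1\log|f_1|+a_1,\ \dots,\ c_m\log|f_m|+a_m) \]
with $f_i\in\cO(U)$, $c_i\in\Q_{>0}$ and $a_i\in\R$. It is stable under maxima, sums and positive rational multiples. Its closure $\cP(U)$ for uniform convergence on compact sets is a convex cone stable under maxima. Hence $\cP(U)$ is also stable under composition with convex increasing functions.

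\begin{defn}\label{def:psh}
A function $\ph:X\to\R$ is \emph{plurisubharmonic} (psh) if every point has a neighbourhood $U$ with $\ph|_U\in\cP(U)$. A psh function $\ph$ \emph{can be raised at $x$ within} an open set $U$ if there is a continuous $\theta\ge0$, with compact support in $U$, such that $\theta(x)>0$ and $\ph+\theta$ is psh. We call $\ph$ \emph{strictly psh} if it can be raised at every point within every open neighbourhood. We call it \emph{admissible} if it can be raised at every point within some chart.
\end{defn}

By convexity $\theta$ can be replaced by $s\theta$ for $0<s<1$. Strictly psh functions are admissible. Both properties are preserved by positive multiples and by adding a psh function.

\begin{rem}
This is a weak form of the classical requirement that $\ph$ stay psh under small perturbations. The other classical formulation, that every point lie in a chart on which $\ph-\eta\sum|j_i|^2$ is psh for some $\eta>0$, also implies admissibility. To see this, view $\sum|j_i|^2$ as a convex function of the $\log|j_i|$, and take its maximum with $\ell+\delta$, where $\ell$ is its affine tangent at the point and $\delta>0$ is small.
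\end{rem}

\begin{lem}\label{lem:local}
If $W$ is a chart of $X$ and $\psi\in\cP(W)$, then every set $\{\psi<c\}$ is Runge in $W$, for every coherent sheaf on $X$.
\end{lem}
\pf A polyhedron (\ref{eq:poly}) is Runge in $W$ by Lemma \ref{lem:chart}, because its coordinates and generators of $\cF$ are defined on $W$ and polynomials are dense. Let $K\subset\{\psi<c\}$ be compact. Choose $\rho<r$ and $\delta>0$ with $K\subset W(\rho)$ and $\psi<c-2\delta$ on $K$. Choose $u\in\cT(W)$ with $|u-\psi|<\delta$ on $\ol{W(\rho)}$. Then $W(\rho)\cap\{u<c-\delta\}$ is a polyhedron which contains $K$ and is relatively compact in $\{\psi<c\}$. So $\{\psi<c\}$ is an increasing union of polyhedra, and Lemma \ref{lem:union} applies. \epf

We call $X$ \emph{holomorphically separable} if for all $x\ne y$ there is $f\in\cO(X)$ with $|f(x)|\ne|f(y)|$. Subspaces of $\A^n$ have this property.

\begin{lem}\label{lem:SW}
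Let $X$ be holomorphically separable.
\begin{enumerate}
\item If $K$ is compact, $V$ is open and $x\in K\cap V$, there are $u\le v$ in $\cT(X)$ with $u(x)<v(x)$ and $u=v$ near $K\setminus V$.
\item $X$ carries a non-negative strictly psh function.
\end{enumerate}
\end{lem}
\pf (1) The differences of elements of $\cT(X)$ form a $\Q$-vector lattice which contains the constants and separates points. By the Stone--Weierstrass theorem some difference $v-u$ is positive at $x$ and negative on $K\setminus V$. Replace $v$ by $\max(u,v)$.

(2) Let $x$ lie in an open set $U$. Apply (1) to a compact neighbourhood $K\subset U$ of $x$ and to its interior. Let $\theta$ be $v-u$ on $K$ and $0$ elsewhere. Locally $u+\theta$ equals $u$ or $v$. So $u$ can be raised within $U$ at all points near $x$. Let $U$ run through a countable basis, and cover each $U$ by countably many such neighbourhoods. This gives a sequence $u_k\in\cT(X)$, which we make non-negative by adding constants. If $\eta_k>0$ decreases fast enough, $\sum\eta_ku_k$ converges uniformly on compact sets and is strictly psh. \epf

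\subsection{The vanishing theorem}

The next lemma replaces an admissible function by a finite-dimensional family to which Lemma \ref{lem:local} applies.

\begin{lem}\label{lem:family}
Let $\ph$ be an admissible exhaustion of $X$, let $b\in\R$ and let $\delta>0$. There are charts $V_1,\dots,V_m$ and continuous functions $\psi,\chi_1,\dots,\chi_m$ on $X$ such that:
\begin{enumerate}
\item $\chi_i\ge0$, $\chi_i=0$ outside $V_i$, and $\sum\chi_i>0$ on $\{\ph\le b\}$;
\item for $t\in[0,1]^m$ the function $\psi_t=\psi+\sum t_i\chi_i$ satisfies $\ph\le\psi_t\le\ph+\delta$ and belongs to $\cP(V_i)$ for every $i$.
\end{enumerate}
\end{lem}
\pf Put $K=\{\ph\le b\}$. Choose finitely many $\theta_k$ as in Definition \ref{def:psh}, supported in charts $W_k$, such that $\theta_k\le\delta$ and the sets $\{\theta_k>0\}$ cover $K$. For $x\in K$ choose a chart $V_x\ni x$ so small that $\ph$ and all the $\ph+\theta_k$ belong to $\cP(V_x)$, and that for each $k$ either $V_x\subset W_k$ or $V_x$ misses $\operatorname{supp}\theta_k$.

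Fix $x$, and choose $k$ with $a=\theta_k(x)/2>0$. Apply Lemma \ref{lem:SW}(1) on $W_k^+$ to $\operatorname{supp}\theta_k$ and $V_x$. Scale the resulting $u\le v$ so that $|u|,|v|<a$ on $W_k$. On $W_k$ put
\[ \alpha_x=\max(\ph,\ \ph+\theta_k+u-a),\qquad\beta_x=\max(\ph,\ \ph+\theta_k+v-a). \]
Both equal $\ph$ off $\operatorname{supp}\theta_k$, and we extend them to $X$ by $\ph$. They belong to $\cP(V_y)$ for every $y\in K$, and $\ph\le\alpha_x\le\beta_x\le\ph+\delta$. The difference $\beta_x-\alpha_x$ is positive at $x$ and vanishes outside $V_x$.

Choose $x_1,\dots,x_m$ such that the sets $\{\beta_{x_i}>\alpha_{x_i}\}$ cover $K$. Put $V_i=V_{x_i}$, $\psi=\frac1m\sum\alpha_{x_i}$ and $\chi_i=\frac1m(\beta_{x_i}-\alpha_{x_i})$. Each $\psi_t$ is a convex combination of the $\alpha_{x_i}$ and $\beta_{x_i}$. \epf

\begin{lem}\label{lem:machine}
In the situation of Lemma \ref{lem:family}, put $U(t,c)=\{\psi_t<c\}$ and $\one=(1,\dots,1)$. For every coherent sheaf on $X$ and all $c\le c'<b$, the set $U(\one,c)$ is Runge in $U(\one,c')$.
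\end{lem}
\pf Suppose that $t'$ is obtained from $t$ by increasing the $i$-th coordinate. By Lemma \ref{lem:local}, Lemma \ref{lem:bump} applies to $U(t',c)\subset U(t,c)$ and $V_i$. It also applies to the products of these sets with $\Delta$, because $V_i\times\Delta$ is a chart of $X\times\A^1$. Changing one coordinate at a time, we see that
\[ H^1(U(0,c)\times\Delta,\wt\cF)\to H^1(U(t,c)\times\Delta,\wt\cF) \]
is surjective. If all $t_i>0$ and $c<b$, then $U(t,c)\Subset U(0,c)$. Theorem \ref{thm:count} then shows that $H^1(U(t,c),\cF)$ is countable.

Let $h=\frac12\one$. The second part of Lemma \ref{lem:bump} now applies to each step from $h$ to $\one$. So for $c<b$, restriction from $U(h,c)$ to $U(\one,c)$ is bijective on higher cohomology and has dense image on sections. Choose $\eta>0$ with $\frac12\sum\chi_i\ge\eta$ on $\{\ph\le b\}$. For $c\le c'\le c+\eta$ and $c'<b$ we have
\[ U(\one,c)\subset U(\one,c')\subset U(h,c)\subset U(h,c'). \]
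The first three terms show that $\cF(U(\one,c'))\to\cF(U(\one,c))$ has dense image. If $U(\one,c)$ is acyclic, so is $U(h,c)$, and the last three terms show that $U(\one,c')$ is acyclic. Since $U(\one,c)$ is empty for very negative $c$, finitely many steps give the result. \epf

\begin{thm}\label{thm:B}
Let $X$ have an admissible exhaustion $\ph$, and let $\cF$ be coherent on $X$. Then $X$ is acyclic, and $\{u<0\}$ is Runge in $X$ for every psh function $u$ on $X$.
\end{thm}
\pf Write $X_c=\{\ph<c\}$. Let $a<a'$, and apply Lemmas \ref{lem:family} and \ref{lem:machine} with $\delta=a'-a$ and $b>a'+1+\delta$. The set $U_0=U(\one,a')$ satisfies $X_a\subset U_0\subset X_{a'}$. It is Runge in $U(\one,a'+1+\delta)$, hence in $X_{a'+1}$. In the same way we find, for $k\ge1$, sets $U_k$ between $X_{a'+k-1}$ and $X_{a'+k}$ which are Runge in $X_{a'+k+1}$. Each $U_k$ is Runge in $U_{k+1}$. By Lemma \ref{lem:union}, $X$ is acyclic and $U_0$ is Runge in $X$. Every $X_c$ is an increasing union of such sets $U_0$, so it is Runge in $X$.

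We may assume $\ph>0$. The functions $u_k=\max(u,-1)+\ph/k$ are admissible exhaustions, and $\{u<0\}$ is the increasing union of the sets $\{u_k<0\}$. Apply the first part to each $u_k$, and then Lemma \ref{lem:union}. \epf

\section{Stein spaces over $\Z$}

In complex geometry one passes from Theorem B to holomorphic convexity by using the ideal sheaves of points. Most points of our spaces have no such ideal. We use instead, for a chart $W$ of $X$ with coordinates $j:W\to D=D(r)$, the closed immersion
\[ \gamma=(\mathrm{incl},j):W\to X\times D. \]

\begin{defn}
The \emph{hull} of a compact set $K\subset X$ is
\[ \wh K=\{x\in X:|f(x)|\le\|f\|_K\text{ for all }f\in\cO(X)\}. \]
The space $X$ is \emph{holomorphically convex} if all hulls are compact. It is \emph{Stein} if it is holomorphically convex and holomorphically separable.
\end{defn}

\begin{lem}\label{lem:product}
If $X$ has an admissible exhaustion, so does $X\times D(r)$. In particular $D(r)$ has one.
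\end{lem}
\pf Let $\ph$ be the exhaustion of $X$. Put $\ell=\max_i\log(|S_i|/r_i)$ and $u_k=\max(0,k\ell+1)$. The sum $\Phi=\ph+\sum_{k\ge1}u_k$ is locally finite, and it is a psh exhaustion of $X\times D(r)$. Let $y$ be a point over $x\in X$. Let $\theta\le1/2$ raise $\ph$ at $x$ within a chart $W$, and choose $k$ with $u_k(y)=0$. The function $\Theta=\max(0,\theta-u_k)$ is positive at $y$ and has compact support in a chart $W\times D(\rho)$. Moreover
\[ \Phi+\Theta=\max\Big(\Phi,\ \ph+\theta+\sum_{i\ne k}u_i\Big) \]
is psh. For the last statement take $X=\cM(\Z)$, which is a compact chart, with $\ph=0$. \epf

\begin{prop}\label{prop:A}
Let $X$ have an admissible exhaustion.
\begin{enumerate}
\item Every coherent sheaf on $X$ is generated by its global sections.
\item For every compact $K\subset X$ there is a morphism $X\to\A^N$ which is injective on $K$. In particular $X$ is holomorphically separable.
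\end{enumerate}
\end{prop}
\pf (1) Let $W$ be a chart containing $x$. By Lemma \ref{lem:product} and Theorem \ref{thm:B}, the map $\gamma^*:\wt\cF(X\times D)\to\cF(W)$ is surjective. By Lemma \ref{lem:exp}, every $s\in\cF(W)$ is therefore a convergent sum $\sum s_\alpha j^\alpha$ with $s_\alpha\in\cF(X)$. Proposition \ref{prop:top}(3) shows that $s_x$ lies in the submodule generated by $\cF(X)$. These germs generate $\cF_x$.

(2) Let $p_1,p_2:X\times X\to X$ be the projections, and put $\delta f=p_1^*f-p_2^*f$. We claim that the $\delta f$ with $f\in\cO(X)$ generate the ideal sheaf of the diagonal. By (1) for $X\times D$, this ideal is generated on $X\times W$ by the restrictions of the functions $h=\sum h_\alpha S^\alpha\in\cO(X\times D)$ with $\gamma^*h=0$. For such an $h$,
\[ h|_{X\times W}=h|_{X\times W}-p_2^*\gamma^*h=\sum(\delta h_\alpha)\,p_2^*j^\alpha . \]
The claim follows from Proposition \ref{prop:top}(3).

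By coherence, finitely many $\delta f_1,\dots,\delta f_N$ generate the ideal on the compact set $p_1^{-1}(K)\cap p_2^{-1}(K)$. If $x,y\in K$ have the same image under $(f_1,\dots,f_N)$, some point over $(x,y)$ is a common zero of the $\delta f_i$. It lies on the diagonal, so $x=y$. \epf

\begin{prop}\label{prop:hull}
Let $X$ have an admissible exhaustion $\ph$. For every non-empty compact $K\subset X$,
\[ \wh K=\{x\in X:u(x)\le\max_Ku\text{ for all psh functions }u\text{ on }X\}. \]
In particular $\wh K$ is compact.
\end{prop}
\pf The functions $\max(\log|f|,a)$ give the inclusion $\supset$. For the converse, suppose that $x\in\wh K$ and $u(x)>\max_Ku$. After replacing $u$ by $\max(u,\max_Ku)+\eta\ph$ with $\eta>0$ small, we may assume that $u$ is an exhaustion. Choose $c$ with $\max_Ku<c<u(x)$ and put $U=\{u<c\}$. By Theorem \ref{thm:B}, $\cO(X)$ is dense in $\cO(U)$. Since $x\in\wh K$, evaluation at $x$ extends to a ring homomorphism
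\[ e:\cO(U)\to\cH(x)\quad\text{with}\quad|e(s)|\le\|s\|_K. \]

Choose a chart $W\ni x$ disjoint from $\ol U$, and $\rho<r$ with $x\in W(\rho)$. By Proposition \ref{prop:A}(1) for $X\times D$, there are finitely many $h_i\in\cO(X\times D)$ with $\gamma^*h_i=0$ and with no common zero on the compact set $\ol U\times\ol D(\rho)$. The space $U$ is holomorphically separable and has the psh exhaustion $1/(c-u)$. By Lemma \ref{lem:SW}(2) it has an admissible one. So Theorem \ref{thm:B} holds on $U\times D(\rho)$, and we can solve $\sum g_ih_i=1$ there.

By Lemma \ref{lem:exp}, the formula $\sum s_\alpha S^\alpha\mapsto\sum e(s_\alpha)j(x)^\alpha$ defines a ring homomorphism $\cO(U\times D(\rho))\to\cH(x)$. It sends $h_i$ to $(\gamma^*h_i)(x)=0$. This contradicts $\sum g_ih_i=1$. \epf

We can now solve the Levi problem.

\begin{thm}\label{thm:levi}
For a space $X$ over $\Z$ the following are equivalent.
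\begin{enumerate}
\item $X$ has a strictly plurisubharmonic exhaustion.
\item $X$ has an admissible exhaustion.
\item Every compact subset of $X$ lies in a chart whose coordinates are restrictions of elements of $\cO(X)$.
\item $X$ is Stein.
\end{enumerate}
In particular, a Stein space is an increasing union of dagger affinoids embedded in polydiscs by global functions.
\end{thm}
\pf (1)$\Rightarrow$(2) is clear.

(2)$\Rightarrow$(3). Let $K$ be compact. By Proposition \ref{prop:hull}, $\wh K$ has a relatively compact open neighbourhood $U$. By Proposition \ref{prop:A}(2) and the compactness of $\partial U$, there are $f\in\cO(X)^N$ and a polyradius $r$ such that $f$ is injective on $\ol U$, and $P=f^{-1}(D(r))$ contains $K$ and misses $\partial U$. The set $Q=P\cap U$ is open and closed in $P$, so by Theorem \ref{thm:B} $\cO(X)$ is dense in $\cO(Q)$. The morphism $f:Q\to D(r)$ is proper and injective, so $\cG=f_*\cO_Q$ is coherent.

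The identity $\cG(D(r))\to\cO(Q)$ is continuous by Proposition \ref{prop:top}(1) and (2), hence a homeomorphism. So $\cO(X)$ is dense in $\cG(D(r))$. By Propositions \ref{prop:A}(1) and \ref{prop:top}(3), it generates $\cG$. Choose $\rho<\rho^+<r$ with $f(K)\subset D(\rho)$. Choose $g_1,\dots,g_l\in\cO(X)$ generating $\cG$ on $\ol D(\rho^+)$, and $s_i^+>s_i>\|g_i\|_{\ol U}$. Then
\[ (f,g):Q\cap f^{-1}(D(\rho^+))\to D(\rho^+)\times D(s^+) \]
is finite, injective and surjective on local rings. It is a closed immersion by Remark \ref{rem:LP}, and the preimage of $D(\rho)\times D(s)$ is the required chart.

(3)$\Rightarrow$(4). Separability is clear. Let $W\supset K$ be a chart with global coordinates $f$ and polyradius $r$. It suffices to show that a point $x\notin W$ is not in $\wh K$. This is clear if $f(x)\notin D(r)$. Otherwise take a chart with global coordinates containing $\ol W\cup\{x\}$, shrink it slightly, and intersect it with $f^{-1}(D(r))$. The result is a polyhedron $P$ with global coordinates, so $\cO(X)$ is dense in $\cO(P)$. As $W\to D(r)$ is proper, $W$ is open and closed in $P$. Approximating the function which is $0$ on $W$ and $1$ on $P\setminus W$ shows that $x\notin\wh K$.

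(4)$\Rightarrow$(1). Exhaust $X$ by compact sets $K_k=\wh K_k$ with $K_k\subset K_{k+1}^\circ$. By compactness there is $u_k\in\cT(X)$ with $u_k\ge0$, $u_k=0$ on $K_k$ and $u_k\ge k$ on $K_{k+2}\setminus K_{k+1}^\circ$. Then $\sum u_k$ is a psh exhaustion. Add the function of Lemma \ref{lem:SW}(2). \epf

\begin{cor}\label{cor:open}
An open subset of $\A^n$, or of any Stein space, is Stein if and only if it has a psh exhaustion.
\end{cor}
\pf Combine Theorem \ref{thm:levi} with Lemma \ref{lem:SW}(2). \epf

\begin{thm}\label{thm:cartan}
Let $X$ be a Stein space over $\Z$ and let $\cF$ be a coherent sheaf on $X$.
\begin{enumerate}
\item $\cF$ is generated by its global sections, and $H^q(X,\cF)=0$ for $q\ge1$.
\item The holomorphic and plurisubharmonic hulls of a compact set coincide.
\item If $K=\wh K$ is compact, every section of $\cF$ near $K$ is a limit of global sections on some neighbourhood of $K$.
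\item Every psh function on $X$ belongs to $\cP(X)$.
\end{enumerate}
\end{thm}
\pf By Theorem \ref{thm:levi}, $X$ has an admissible exhaustion $\ph$. Theorem \ref{thm:B} and Propositions \ref{prop:A} and \ref{prop:hull} give (1) and (2).

(3) Let $N$ be an open neighbourhood of $K$ and let $c>\max_K\ph$. Cover $\{\ph\le c\}\setminus N$ by finitely many sets $\{|f_i|>r_i\}$ with $r_i>\|f_i\|_K$. Let $u$ be the maximum of $\ph-c$ and the $\log(|f_i|/r_i)$. Then $K\subset\{u<0\}\subset N$, and Theorem \ref{thm:B} applies.

(4) We follow the classical argument with Hartogs series \cite{Br}, \cite{Si}. Let $u$ be psh, $K$ compact, $x\in K$ and $\delta>0$. In $X\times D(R)$, with one variable $S$ and $R$ large, let $K'$ be the compact set of points over $K$ where $|S|\le e^{-u}$. Let $y$ be a point over $x$ with $|S(y)|=e^{\delta-u(x)}$. By Lemma \ref{lem:product} and Proposition \ref{prop:hull}, $y$ is not in the hull of $K'$. After taking a power we get a function $F=\sum f_kS^k$ and $M>\|F\|_{K'}$ with $|F(y)|>M/(1-e^{-\delta})$.

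The Cauchy inequalities over the fields $\cH(x')$, $x'\in K$, give $|f_k|\le Me^{ku}$ on $K$. The lower bound on $|F(y)|$ forces $|f_k(x)|>Me^{k(u(x)-2\delta)}$ for some $k\ge1$. So $\frac1k\log(|f_k|/M)$ is at most $u$ on $K$ and exceeds $u-2\delta$ near $x$. The maximum of finitely many such functions approximates $u$ on $K$ within $2\delta$. \epf

\section{Heights and Stein domains}\label{sec:heights}

In this section we apply Corollary \ref{cor:open} to domains on which no functions other than polynomials are given in advance.

\subsection{The spaces $V(\Omega)$}

The Archimedean points of $\A^n$ are the semi-norms $f\mapsto|f(z)|^\eps$, with $0<\eps\le1$ and $z\in\C^n$ taken up to conjugation. We write them $(z,\eps)$. The function $\eps=\log^+|2|/\log2$ is continuous on $\A^n$ and vanishes exactly at the non-Archimedean points. Put $\|T\|=\max|T_i|$ and $\|z\|=\max|z_i|$.

From now on $\Omega\subset\C^n$, with $n\ge1$, is a connected open set which contains $0$ and is stable under conjugation. Let $\cO_\R(\Omega)\subset\R[[T]]$ be the Fr\'echet space of holomorphic functions on $\Omega$ with real Taylor series at $0$.

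\begin{defn}
$V(\Omega)\subset\A^n$ is the union of $V_\infty(\Omega)=\{(z,\eps):z\in\Omega\}$ and the set of non-Archimedean points with $\|T\|<1$.
\end{defn}

A non-Archimedean point of $V(\Omega)$ has neighbourhoods
\begin{equation}\label{eq:nbhd}
\{\|T\|<s,\ \eps<\eps_0\}
\end{equation}
with $s<1$ fixed and $\eps_0$ arbitrarily small. Their Archimedean points satisfy $\|z\|<s^{1/\eps_0}$. So $V(\Omega)$ is open, and $z$ stays in a compact subset of $\Omega$ on any compact subset of $V(\Omega)$. If $f\in\Z[[T]]$ converges absolutely for $\|z\|\le R\le1$, its tail of order $m$ is $O((sR^{-\eps_0})^m)$ on (\ref{eq:nbhd}) once $sR^{-\eps_0}<1$. So $f$ is an analytic function there.

Analytic functions are local uniform limits of rational functions over $\Q$. On the Archimedean part they are therefore the holomorphic functions of $z$ which commute with conjugation. In particular $\cO(V_\infty(\Omega))=\cO_\R(\Omega)$.

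If $G$ is a real-valued, continuous, conjugation-invariant psh function in the classical sense, then $\eps G(z)$ is psh in ours. Indeed, by Bremermann's theorem \cite{Br}, \cite{Si}, $G$ is locally a uniform limit of functions $\max c_i\log|f_i|$ with $f_i$ holomorphic. We may arrange that the $f_i$ commute with conjugation. Near a non-real point, extend them by symmetry. Near a real point, replace $f_i$ by $f_i^k+f_i^{*k}$ and $\sqrt{-1}(f_i^k-f_i^{*k})$, and $c_i$ by $c_i/k$, where $f^*(z)=\ol{f(\bar z)}$ and $k$ is large.

When $\Omega$ is pseudoconvex we fix a conjugation-invariant psh exhaustion $\tau\ge0$ of $\Omega$ which vanishes near $0$.

\begin{lem}\label{lem:crit}
Let $\Omega$ be pseudoconvex. Suppose that for every compact $L\subset\Omega$ there is a continuous, conjugation-invariant psh function $G:\Omega\to[-\infty,\infty)$, negative on $L$, which near $0$ has the form $c\log\max_i|f_i|$. Here $c\in\Q_{>0}$, and the $f_i$ are finitely many convergent elements of $\Z[[T]]$ generating an ideal between $(T)^k$ and $(T)$ for some $k$. Then $V(\Omega)$ is Stein.
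\end{lem}
\pf Near $0$ we have $\max|f_i(z)|\ge\mathrm{const}\cdot\|z\|^k$. Outside a small ball we may thus replace $G$ by its maximum with a very negative constant. Define $w$ on $V(\Omega)$ as $\max(\eps G(z),-1)$ at the Archimedean points and as $\max(c\log\max|f_i|,-1)$ at the others. The second formula is valid on the neighbourhoods (\ref{eq:nbhd}) and near $z=0$, so $w$ is psh. At non-Archimedean points $\|T\|^k\le\max|f_i|\le\|T\|$. Hence $w$ is negative at these points and wherever $z\in L$, and for some $C$
\begin{equation}\label{eq:lower}
w\ge C\,(\min(0,\log\|T\|)-\eps).
\end{equation}

Take increasing compact sets $K_m$ whose interiors cover $V(\Omega)$, and functions $w_m$ of this kind with $w_m\le-\delta_m<0$ on $K_m$. Put
\[ \ph=\log^+\|T\|+\eps\tau(z)+\sum_m\max(0,1+w_m/\delta_m), \]
where $\eps\tau(z)$ is extended by zero. The sum is locally finite, so $\ph$ is psh. The set $\{\ph\le a\}$ is relatively compact in $\A^n$. Suppose that a sequence in it converges to $x\notin V(\Omega)$. The term $\eps\tau(z)$ shows that $x$ is not Archimedean. So $\eps(x)=0$ and $\|T(x)\|\ge1$. By (\ref{eq:lower}), each term of the sum has lower limit at least $1$ along the sequence, which is absurd. Thus $\ph$ is an exhaustion, and Corollary \ref{cor:open} applies. \epf

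\begin{lem}\label{lem:small}
Suppose that $\R[[T]]=\Z[[T]]+\cO_\R(\Omega)$, and let $L\subset\Omega$ be a compact set containing $0$. Let $J\subset\Z[[T]]$ be the ideal generated by the $f\in\Z[[T]]\cap\cO_\R(\Omega)$ with $\|f\|_L<1$. Then $(T)^k\subset J\subset(T)$ for some $k$.
\end{lem}
\pf The generators vanish at $0$, since $f(0)$ is an integer. Give $\Z[[T]]$ and $\R[[T]]$ the product topologies. By Lemma \ref{lem:open}, the sum map $\Z[[T]]\oplus\cO_\R(\Omega)\to\R[[T]]$ is open. So there is $k$ such that every element of $(T)^k\R[[T]]$ has the form $g+f$ with $g\in\Z[[T]]$ and $\|f\|_L<1/3$.

Let $s\in(T)^k\Z[[T]]$. Write $2^{-m}s=g_m+f_m$ in this way, with $g_0=s$ and $f_0=0$. Since $2^{-m}s\to0$, we may arrange that $g_m\to0$. Now $g_m-2g_{m+1}=2f_{m+1}-f_m$ is one of the generators of $J$. So $s\equiv2^mg_m$ modulo $J$, and $2^mg_m\to0$ in the $(T)$-adic topology. Ideals of the Noetherian ring $\Z[[T]]$ are closed for this topology, so $s\in J$. \epf

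\begin{thm}\label{thm:lattice}
The following are equivalent.
\begin{enumerate}
\item $V(\Omega)$ is Stein.
\item $\Omega$ is pseudoconvex and $H^1(V(\Omega),\cO)=0$.
\item $\Omega$ is pseudoconvex and $\R[[T]]=\Z[[T]]+\cO_\R(\Omega)$.
\end{enumerate}
\end{thm}
\pf (1)$\Rightarrow$(2). A psh exhaustion of $V(\Omega)$ restricts to one of $\Omega$ on the fibre $\eps=1$. The vanishing is Theorem \ref{thm:cartan}.

(2)$\Rightarrow$(3). Modulo $\Z[[T]]$, a real series $F$ has bounded coefficients. It then converges on a polydisc $B=\{\|z\|<s\}\subset\Omega$ with $s<1$. Cover $V(\Omega)$ by $V(B)$ and $V_\infty(\Omega)$, which meet in $V_\infty(B)$. By (2), $F=g+f$ with $g\in\cO(V(B))$ and $f\in\cO_\R(\Omega)$. As $V(B)$ contains $D(s,\dots,s)$, we have $g\in\Z[[T]]$.

(3)$\Rightarrow$(1). Finitely many of the generators in Lemma \ref{lem:small} already generate $J$. Call them $f_i$, and apply Lemma \ref{lem:crit} with $G=\log\max|f_i|$. \epf

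\subsection{The Azukawa height}

The pluricomplex Green function $g_\Omega$ is the supremum of the negative psh functions on $\Omega$ which are at most $\log\|z\|+O(1)$ near $0$. The logarithm of the Azukawa metric at $0$ is
\[ a_\Omega(v)=\limsup_{\lambda\to0}\,\big(g_\Omega(\lambda v)-\log|\lambda|\big)\in[-\infty,\infty). \]
It satisfies $a_\Omega(\lambda v)=a_\Omega(v)+\log|\lambda|$, and it decreases under holomorphic maps fixing $0$. If $\Omega$ is pseudoconvex and balanced, meaning that $\lambda\Omega\subset\Omega$ for $|\lambda|\le1$, then $e^{a_\Omega}$ is the Minkowski functional of $\Omega$. For these facts see \cite{JP}.

Suppose that $\Omega$ is bounded and hyperconvex, that is, it carries a negative continuous psh function tending to $0$ at the boundary. Then $g_\Omega$ is psh, negative, and continuous off $0$ \cite{De}. By Zwonek's theorem \cite{Zw}, $a_\Omega$ is continuous off $0$ and the upper limit is a limit. The limit is uniform on the unit sphere, since for each $\eta>0$ we have $g_\Omega\circ A\le g_\Omega+\eta$ on $\{g_\Omega<-\eta\}$ for all linear maps $A$ close to the identity. Thus $a_\Omega$ is psh and
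\begin{equation}\label{eq:zw}
g_\Omega(z)-a_\Omega(z)\to0\quad\text{as }z\to0.
\end{equation}

\begin{defn}
Let $a$ be a function on $\C^n\setminus\{0\}$ with $a(\lambda v)=a(v)+\log|\lambda|$. For a number field $K$ and $v\in K^n\setminus\{0\}$ put
\[ h_a(v)=\frac1{[K:\Q]}\Big(\sum_{\sigma:K\to\C}a(\sigma v)+\sum_{\mathfrak p}\log\max_i|v_i|_{\mathfrak p}\Big), \]
where $|x|_{\mathfrak p}=N(\mathfrak p)^{-\operatorname{ord}_{\mathfrak p}x}$. By the product formula this is a function on $\mathbb P^{n-1}(\ol\Q)$. For $a=a_\Omega$ we call it the \emph{Azukawa height} $h_\Omega$.
\end{defn}

We use Zhang's arithmetic Nakai--Moishezon criterion \cite[\S\S4--5]{Zh} for $\cO(1)$ on $\mathbb P^{n-1}_\Z$; for continuous metrics see \cite{Mo}. In this case it reads as follows. \emph{If $a$ is continuous, psh and conjugation-invariant and $\inf h_a>0$, then for large $k$ the homogeneous polynomials of degree $k$ in $\Z[T]$ have a $\Z$-basis $(P_i)$ with $|P_i|\le e^{ka}$.}

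\begin{thm}\label{thm:height}
Let $\Omega$ be pseudoconvex. If $h_\Omega\ge0$ on $\mathbb P^{n-1}(\ol\Q)$, then $V(\Omega)$ is Stein. If $\Omega$ is balanced, the converse holds.
\end{thm}
\pf We check the hypothesis of Lemma \ref{lem:crit} for a compact set $L$. For large $c$, the component $\Omega'$ of $\{\tau<c\}$ containing $0$ contains $L$. It is bounded, hyperconvex and stable under conjugation. Write $g=g_{\Omega'}$ and $a=a_{\Omega'}$, and choose $\delta>0$ with $g\le-3\delta$ on $L$. Since $a\ge a_\Omega$, we have $h_{a+\delta}\ge\delta$. Zhang's criterion gives homogeneous polynomials $P_i$ of degree $k$ which generate $(T)^k$ and satisfy
\[ u:=\tfrac1k\log\max|P_i|\le a+\delta. \]

By (\ref{eq:zw}) there is a small closed ball $B\subset\Omega'$ about $0$ with $u<0$ on $B$ and $g+3\delta>u$ on $\partial B$. For small $\eta>0$, the function $G_1=(1+\eta)g+3\delta$ still exceeds $u$ on $\partial B$. It is negative on $L$. Near $0$ it is smaller than $u$, because $u$ and $g$ are both $\log\|z\|+O(1)$. Choose $c'<c$ with $\tau<c'$ on $L\cup B$. Choose $M$ so large that $G_2=M(\tau-c')$ is smaller than $G_1$ on $\partial B$ and larger than $3\delta$ on $\partial\Omega'$. Put
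\[ G=\begin{cases}\max(u,G_1)&\text{on }B,\\ \max(G_1,G_2)&\text{on }\Omega'\setminus B,\\ G_2&\text{on }\Omega\setminus\Omega'.\end{cases} \]
This function is continuous, psh, conjugation-invariant and negative on $L$, and it equals $u$ near $0$. So $V(\Omega)$ is Stein.

Conversely, let $\Omega$ be balanced and $V(\Omega)$ Stein. Let $v\in K^n\setminus\{0\}$ and choose $t_\sigma>e^{a_\Omega(\sigma v)}$ for each $\sigma$. The union $L$ of the discs $\{\lambda\,\sigma v:|\lambda|\le1/t_\sigma\}$ is compact in $\Omega$. By Theorem \ref{thm:lattice}, Lemma \ref{lem:small} applies. Since $J\supset(T)^k$, one of the generators of $J$ has a homogeneous component $P$, of degree $d\ge1$, with $P(v)\ne0$. Cauchy's inequality gives $|P(\sigma v)|\le t_\sigma^d$, and $|P(v)|_{\mathfrak p}\le\max|v_i|_{\mathfrak p}^d$ because $P$ has integer coefficients. The product formula for $P(v)$ yields
\[ 0\le\sum_\sigma\log t_\sigma+\sum_{\mathfrak p}\log\max_i|v_i|_{\mathfrak p}. \]
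Letting each $t_\sigma$ decrease to $e^{a_\Omega(\sigma v)}$ gives $h_\Omega(v)\ge0$. \epf

For the Euclidean ball of radius $R$ the minimum of $h_\Omega$ is $-\log R$. So $V(\Omega)$ is Stein exactly when $R\le1$, although all its fibres are Stein for every $R$. The next statement involves only classical function theory. For the unit disc in $\C$, results of this type are in \cite{Po1}.

\begin{cor}
Let $\Omega$ be pseudoconvex with $h_\Omega\ge0$, and let $A$ be the ring of holomorphic functions on $\Omega$ with integer Taylor coefficients at $0$. Let $Z$ be a closed analytic subset of $\Omega$, stable under conjugation, with $0\notin Z$. Then $Z$ is the common zero set of a family of elements of $A$. Every holomorphic function on $Z$ which commutes with conjugation extends to an element of $A$.
\end{cor}
\pf The ideal of $Z$ defines a closed subspace of $V_\infty(\Omega)$. It misses the neighbourhoods (\ref{eq:nbhd}) for small $\eps_0$, so it is a closed subspace of $V(\Omega)$. Functions on $V(\Omega)$ give elements of $A$, since $V(\Omega)$ contains a polydisc $D(s,\dots,s)$. Apply Theorems \ref{thm:height} and \ref{thm:cartan}(1) to the ideal sheaf of this subspace. \epf

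\begin{rem}
For domains which are not balanced the height condition is not necessary. Let $\Omega=\{|z_1|<1,\ |z_2^2-4z_1|<1\}$. Lemma \ref{lem:crit} applies with $f_1=T_1$ and $f_2=T_2^2-4T_1$, so $V(\Omega)$ is Stein. But $\Omega$ contains the disc $\{(\lambda^2/4,\lambda):|\lambda|<2\}$, so $h_\Omega(0:1)\le-\log2$. The example is modelled on Laufer's exceptional curves whose normal bundle is not negative \cite{La}.
\end{rem}

\begin{thebibliography}{BBK}

\bibitem[AG]{AG} A. Andreotti and H. Grauert, \emph{Th\'eor\`emes de finitude pour la cohomologie des espaces complexes}, Bull. Soc. Math. France \textbf{90} (1962).

\bibitem[BB]{BB} F. Bambozzi and O. Ben-Bassat, \emph{Dagger geometry as Banach algebraic geometry}, J. Number Theory \textbf{162} (2016).

\bibitem[BBK]{BBK} F. Bambozzi, O. Ben-Bassat and K. Kremnizer, \emph{Stein domains in Banach algebraic geometry}, J. Funct. Anal. \textbf{274} (2018).

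\bibitem[BK]{BK} H. Becker and A. S. Kechris, \emph{The descriptive set theory of Polish group actions}, Cambridge University Press, 1996.

\bibitem[Ber]{Ber} V. G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem[BC]{BC} J.-B. Bost and F. Charles, \emph{Quasi-projective and formal-analytic arithmetic surfaces}, arXiv:2206.14242.

\bibitem[Br]{Br} H. J. Bremermann, \emph{On the conjecture of the equivalence of the plurisubharmonic functions and the Hartogs functions}, Math. Ann. \textbf{131} (1956).

\bibitem[CLD]{CLD} A. Chambert-Loir and A. Ducros, \emph{Formes diff\'erentielles r\'eelles et courants sur les espaces de Berkovich}, arXiv:1204.6277.

\bibitem[De]{De} J.-P. Demailly, \emph{Mesures de Monge--Amp\`ere et mesures pluriharmoniques}, Math. Z. \textbf{194} (1987).

\bibitem[Gr1]{Gr1} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. \textbf{68} (1958).

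\bibitem[Gr2]{Gr2} H. Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. \textbf{146} (1962).

\bibitem[Ha]{Ha} D. Harbater, \emph{Convergent arithmetic power series}, Amer. J. Math. \textbf{106} (1984).

\bibitem[JP]{JP} M. Jarnicki and P. Pflug, \emph{Invariant distances and metrics in complex analysis}, 2nd ed., de Gruyter, 2013.

\bibitem[Ke]{Ke} A. S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem[Ki]{Ki} R. Kiehl, \emph{Theorem A und Theorem B in der nichtarchimedischen Funktionentheorie}, Invent. Math. \textbf{2} (1967).

\bibitem[La]{La} H. B. Laufer, \emph{On $\mathbf{CP}^1$ as an exceptional set}, in Recent developments in several complex variables, Ann. of Math. Stud. \textbf{100}, 1981.

\bibitem[LP]{LP} T. Lemanissier and J. Poineau, \emph{Espaces de Berkovich globaux: cat\'egorie, topologie, cohomologie}, Birkh\"auser, 2024; arXiv:2010.08858.

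\bibitem[MP]{MP} M. Maculan and J. Poineau, \emph{Notions of Stein spaces in non-Archimedean geometry}, J. Algebraic Geom. \textbf{30} (2021).

\bibitem[Mo]{Mo} A. Moriwaki, \emph{Semiample invertible sheaves with semipositive continuous hermitian metrics}, Algebra Number Theory \textbf{9} (2015).

\bibitem[Na]{Na} R. Narasimhan, \emph{The Levi problem for complex spaces II}, Math. Ann. \textbf{146} (1962).

\bibitem[PS]{PS} L. Pille-Schneider, \emph{Global pluripotential theory on hybrid spaces}, arXiv:2209.04879.

\bibitem[Po1]{Po1} J. Poineau, \emph{La droite de Berkovich sur $\mathbf Z$}, Ast\'erisque \textbf{334} (2010).

\bibitem[Po2]{Po2} J. Poineau, \emph{Espaces de Berkovich sur $\mathbf Z$: \'etude locale}, Invent. Math. \textbf{194} (2013).

\bibitem[Si]{Si} N. Sibony, \emph{Prolongement des fonctions holomorphes born\'ees et m\'etrique de Carath\'eodory}, Invent. Math. \textbf{29} (1975).

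\bibitem[Zh]{Zh} S. Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. \textbf{8} (1995).

\bibitem[Zw]{Zw} W. Zwonek, \emph{Regularity properties of the Azukawa metric}, J. Math. Soc. Japan \textbf{52} (2000).

\end{thebibliography}

\end{document}
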